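# Square-tiled surfaces with prescribed foliations and an exact number of squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** The asymptotic number of square-tiled surfaces with prescribed horizontal and vertical multicurves and *at most* $L$ squares is known. We determine the asymptotic number with *exactly* $N$ squares. It is the derivative of the known main term times an explicit, non-constant Euler product. We also prove equidistribution at exact area in every stratum whose area form has rank at least four. As an application we count meanders with exactly $2N$ crossings and a given number of minimal arcs.

## 1. Introduction

### Previous results

Let $d=6g-6+2n$, and let $\gamma_1,\gamma_2$ be integral multicurves on $S_{g,n}$. Let $s(\gamma_1,\gamma_2,L)$ count the square-tiled surfaces with at most $L$ squares whose horizontal and vertical multicurves have the types of $\gamma_1$ and $\gamma_2$. Each surface has weight $1/|\mathrm{Aut}|$. The main theorem of Arana-Herrera [A1], obtained by other methods by Delecroix, Goujard, Zograf and Zorich [DGZZ1, DGZZ2], is

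$$s(\gamma_1,\gamma_2,L)\sim C(\gamma_1,\gamma_2)L^d,\qquad C(\gamma_1,\gamma_2)=\frac{c(\gamma_1)c(\gamma_2)}{2^{2g-3+n}b_{g,n}}>0. \tag{1.1}$$

Here $c(\gamma)$ and $b_{g,n}$ are Mirzakhani's constants [M].

The strongest refinement I know is that of Arana-Herrera [A2], building on Eskin, Mirzakhani and Mohammadi [EMM]. It gives an error term $O(L^{h-\kappa})$, for some $\kappa>0$, in each stratum component of dimension $h$. Further cumulative counts appear in [DGZZ3] and [He].

These results all average over the number of squares. The estimate of [A2] gives asymptotics in windows much longer than $L^{1-\kappa}$. We treat windows of length one, that is, the numbers

$$s^=(\gamma_1,\gamma_2,N)=s(\gamma_1,\gamma_2,N)-s(\gamma_1,\gamma_2,N-1).$$

### New results

To cover labelled and unlabelled punctures together, we fix a colouring of the punctures and require all maps to preserve it. Then $C(\gamma_1,\gamma_2)$ denotes $\lim s(\gamma_1,\gamma_2,L)/L^d$.

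Since $s^=(k_1\gamma_1,k_2\gamma_2,N)=s^=(\gamma_1,\gamma_2,N/k_1k_2)$, it suffices to treat *primitive* multicurves, those whose weights have gcd $1$. Arithmetic functions are taken to vanish at non-integers.

Call $\gamma$ *bounding* if its components of odd weight form the boundary of a compact subsurface $Y$ of the closed surface $S_g$. Adjoin to the set of punctures $4g-4+n$ auxiliary points of a new colour. If $Y$ contains $l$ punctures, let $A(\gamma)$ consist of these punctures and any $l-2\chi(Y)$ auxiliary points. For two bounding multicurves put

$$\beta=\mathbb E_\pi\,(-1)^{|A(\gamma_1)\cap\pi A(\gamma_2)|},$$

where $\pi$ is a uniformly random colour-preserving permutation.

**Theorem A.** *Let $d\ge4$, and let $\gamma_1,\gamma_2$ be primitive. As $N\to\infty$ through all integers,*

$$s^=(\gamma_1,\gamma_2,N)=d\,C(\gamma_1,\gamma_2)\left(\sigma_2(N)\prod_{p>2}\frac{1-\mathbf 1_{p\mid N}\,p^{1-d}}{1-p^{-d}}+o(1)\right)N^{d-1}.$$

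*The product is over odd primes, and $\sigma_2$ is as follows.*

- *(a) If neither $\gamma_i$ is bounding, then $\sigma_2(N)=\dfrac{1-\mathbf 1_{2\mid N}\,2^{1-2g}}{1-2^{-2g}}$.*
- *(b) If exactly one is bounding, then $\sigma_2(N)=2\cdot\mathbf 1_{2\mid N}$.*
- *(c) If both are bounding, then $\sigma_2(N)=2\big(1+(-1)^{N/2}\beta\big)$ for even $N$, and $\sigma_2(N)=0$ for odd $N$.*

*In (b) and (c) we exclude $(g,n)=(2,0),(1,2)$. For these two surfaces $\sigma_2$ is given by (5.2).*

The remaining case $d=2$ is an elementary count by Euler's totient.

Now let $\mathcal Q$ be a connected component of a stratum of quadratic differentials, of complex dimension $h$. Put $\rho=2g$ if its elements are squares of Abelian differentials. Otherwise put $\rho=2g-2+\#\{\text{singularities of odd order}\}$. Let $\mu$ be the Masur–Veech probability measure on the unit-area locus. We write $q/T$ for the surface $q$ with all lengths divided by $T$.

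**Theorem B.** *Suppose $\rho\ge4$, which always holds when $g\ge3$. For any $\gamma_1,\gamma_2$ there is a continuous function $\mathfrak F:\widehat{\mathbb Z}\to[0,\infty)$ such that, for every bounded continuous $\Psi$ on the unit-area locus,*

$$\sum_q\frac{\Psi(q/\sqrt N)}{|\mathrm{Aut}\,q|}=\Big(\mathfrak F(N)\int\Psi\,d\mu+o(1)\Big)N^{h-1}.$$

*The sum is over square-tiled surfaces in $\mathcal Q$ of types $\gamma_1,\gamma_2$ with exactly $N$ squares.*

**Corollary C.** *Fix $k\ge4$. The number of closed plane meanders with exactly $2N$ crossings and $k$ minimal arcs is asymptotic to*

$$\frac{(2/\pi^2)^{k-2}}{k!\,(k-3)!}\binom{2k-2}{k-1}^2N^{2k-5}\,\big(1-(-1)^Nb_k\big)\prod_{p>2}\frac{1-\mathbf 1_{p\mid N}\,p^{5-2k}}{1-p^{4-2k}},$$

*where*

$$b_k=\binom{2k-2}{k-1}^{-1}\sum_{j=2}^{k-1}\binom{k+1}{j}\binom{k-3}{j-2}\binom{k-1}{j-1}\binom{2k-2}{2j-2}^{-1}.$$

The Euler product in Theorem A has mean one, so summing over $N$ recovers (1.1). The product does not tend to $1$. Hence the error in (1.1) is not $o(L^{d-1})$, even for integer $L$, and no bound on that error could yield Theorem A. Our $o(1)$ is not effective, so our results do not contain the power saving of [A2].

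### Method

In period coordinates $(x,y)$, the vertical type depends only on $x$, the horizontal type depends only on $y$, and the area is a bilinear form $\omega(x,y)$.

Section 2 shows that the number of solutions of $\omega(x,y)=N$ is nearly periodic in $N$, for *arbitrary* bounded weights on $x$ and on $y$. This is an integer analogue of the finite-field dot product estimate of Hart and Iosevich [HI]. It then suffices to count surfaces whose area lies in an arithmetic progression. We do this in Section 4 by running the non-correlation argument of [DGZZ1] on congruence covers. Section 5 computes the local densities from the monodromy.

## 2. Bilinear equations with arbitrary weights

**Proposition 2.1.** *Let $\omega$ be an integral bilinear form of rank at least $4$ on $\mathbb Z^h$. For $f,F:\mathbb Z^h\to[-1,1]$ supported in the ball of radius $X\ge1$, put*

$$R(N)=\sum_{\omega(x,y)=N}f(x)F(y).$$

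*Then $R(N)\ll_\omega X^{2h-2}$. Moreover, for each $\varepsilon>0$ there are $m\in\mathbb N$, $\eta>0$ and $X_0$, depending only on $\omega$ and $\varepsilon$, such that*

$$|R(N)-R(N')|\le\varepsilon X^{2h-2}$$

*whenever $X\ge X_0$, $N\equiv N'\pmod m$ and $|N-N'|\le\eta X^2$.*

By the Smith normal form we may assume $\omega=\sum d_ix_iy_i$ with $d_1d_2d_3d_4\ne0$. Freeze the coordinates with $i>4$. Substitute $d_iy_i$ for $y_i$, extending $F$ by zero. Since the statement is uniform in $N$, $f$ and $F$, this reduces it to the dot product on $\mathbb Z^4$.

We use the following standard facts from the geometry of numbers. A lattice $L\subset\mathbb Z^4$ has a reduced basis $z_i$, with $\prod|z_i|\asymp\det L$. Any translate of $L$ has $O\big(\prod(1+X/|z_i|)\big)$ points in a ball of radius $X$. If $L$ is primitive, its orthogonal lattice $L^\perp\subset\mathbb Z^4$ has the same determinant.

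Write $y^*=y/\gcd(y)$. For $0<|y|\ll X$ these facts give

$$\#\{x:|x|\ll X,\ x\cdot y=N\}\ll X^3/|y^*|. \tag{2.1}$$

Grouping the vectors $y$ by $y^*$ gives

$$\sum_{0<|y|\le X,\ |y^*|\le Z}X^3/|y^*|\ll X^4Z^2. \tag{2.2}$$

Taking $Z=X$ proves $R(N)\ll X^6$.

**Lemma 2.2.** *Let $1\le H\le X$ and $r(x,u)=\#\{y:|y|\le X,\ x\cdot y=N,\ u\cdot y=0\}$. Summing over linearly independent $x,u\in\mathbb Z^4$ with $|x|\ll X$ and $|u|\ll H$, we have*

$$\sum r(x,u)^{3/2}\ll X^{11/2}H^{5/2}.$$

*Proof.* Let $P$ be the primitive rank-two lattice containing $x$ and $u$. Let $\lambda$ be the length of a shortest nonzero vector of $P^\perp$. Then

$$r(x,u)\ll1+X/\lambda+X^2/\det P.$$

There are $O(X^4H^4)$ pairs, so terms of size at most $X/H$ are acceptable. This disposes of the first term, and of the second when $\lambda>H$.

For $\lambda\le H$, sum over the shortest vector $z$ and apply (2.1) to both $x$ and $u$. The second term contributes

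$$\ll\sum_{0<|z|\le H}\Big(\frac X{|z|}\Big)^{3/2}\frac{X^3H^3}{|z|^2}\ll X^{9/2}H^{7/2}\le X^{11/2}H^{5/2}.$$

For the third term take a reduced basis $z_1,z_2$ of $P$. It satisfies $|z_1|\ll H$, $|z_2|\ll X$ and $|z_1\cdot z_2|\le|z_1|^2$. The number of admissible pairs $(x,u)$ in $P$ is

$$\ll\frac{X^2}{|z_1||z_2|}\Big(\frac{H^2}{|z_1||z_2|}+\frac H{|z_1|}\Big).$$

Therefore

$$\sum_{x,u}(\det P)^{-3/2}\ll X^2\sum_{z_1,z_2}|z_1|^{-7/2}\big(H^2|z_2|^{-7/2}+H|z_2|^{-5/2}\big).$$

We have $\sum_{z_2}|z_2|^{-7/2}\ll X^{1/2}$. For fixed $z_1$, the vector $z_2$ lies in a slab of width $2|z_1|$. This slab has $O(|z_1|Z^3)$ integer points of norm at most $Z$, so $\sum_{z_2}|z_2|^{-5/2}\ll|z_1|X^{1/2}$. The last display is thus $O(X^{5/2}H^{5/2})$. Multiplying by $X^3$ finishes the proof. ∎

*Proof of Proposition 2.1.* Fix a large integer $K$, and let $X$ be large in terms of $K$. Implied constants are absolute. Put

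$$H=\lfloor X/K\rfloor,\qquad M=K!,\qquad W=\lfloor X/(MK^3)\rfloor.$$

Write $f=f_1+f_2$, where $f_1(x)=\mathbb E_{w\in\{1,\dots,W\}^4}f(x+Mw)$. Split $R=R_1+R_2$ accordingly.

*Step 1: $R_2$ is small.* For $u\in\{-H,\dots,H\}^4$ let $A_u(x)=\mathbb E_{1\le k\le K}f_2(x+ku)$. This function is bounded by $2$ and supported in $|x|\ll X$. With $\mathrm e(t)=e^{2\pi it}$, Parseval's identity gives

$$\mathbb E_u\|A_u\|_2^2=\int_{(\mathbb R/\mathbb Z)^4}|\hat f(\xi)|^2\,\big|1-\mathbb E_w\mathrm e(Mw\cdot\xi)\big|^2\,\Phi(\xi)\,d\xi,$$

where $\Phi(\xi)=\mathbb E_u\mathbb E_{k,k'}\,\mathrm e((k-k')u\cdot\xi)\in[0,1]$.

If $\Phi(\xi)>2/K$, then $|\mathbb E_u\mathrm e(ju\cdot\xi)|>1/K$ for some $1\le j<K$. Each $j\xi_i$ is then within $O(K/H)$ of an integer. Since $j\mid M$, we get

$$|1-\mathbb E_w\mathrm e(Mw\cdot\xi)|\ll WMK/H\ll1/K.$$

The integrand is therefore $O(|\hat f|^2/K)$ everywhere, and

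$$\sum_u\|A_u\|_2^2\ll H^4X^4/K. \tag{2.3}$$

Fix $y$ with $|y|\le X$. The form $u\cdot y$ takes $O(HX)$ values on $\{0,\dots,H\}^4$. Taking differences in its largest fibre gives $\gg H^3/X$ admissible vectors $u$ with $u\cdot y=0$. For each of them,

$$\sum_{x\cdot y=N}f_2(x)=\sum_{x\cdot y=N}A_u(x).$$

Averaging over these $u$ and summing over $y$ gives

$$|R_2(N)|\ll\frac X{H^3}\sum_{x,u}|A_u(x)|\,r(x,u).$$

The terms with $u=0$ contribute $O(X^7/H^3)$. There are $O(H^4X)$ dependent pairs with $u\ne0$, each with $r\ll X^3$, and they contribute $O(X^6/K)$. By Hölder's inequality, (2.3) and Lemma 2.2, the independent pairs contribute

$$\ll\frac X{H^3}\Big(\frac{H^4X^4}K\Big)^{1/3}\big(X^{11/2}H^{5/2}\big)^{2/3}=K^{-1/3}X^6.$$

Thus $R_2(N)\ll K^{-1/3}X^6$, uniformly in $N$.

*Step 2: $R_1$ is nearly periodic.* Suppose $N\equiv N'\pmod{M^2}$ and $|N-N'|\le K^{-5}X^2$.

Call $y$ *good* if $|y^*|>X/K$ and $y^\perp$ has no nonzero vector of length at most $X^{1/8}$. The second condition fails for $O(X^{7/2})$ vectors $y$. By (2.1) and (2.2), the vectors that are not good contribute $O(X^6/K^2+KX^{11/2})$ to each of $R_1(N)$ and $R_1(N')$.

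If $y$ is good, then $\gcd(y)<K$, so $v\cdot y=(N'-N)/M$ has an integer solution $v$. Also $y^\perp$ has a basis of vectors of length $O(X^{3/4})$. Reducing $v$ modulo $y^\perp$, we may arrange that

$$|v|\ll\frac{|N'-N|}{M|y|}+X^{3/4}\ll\frac WK.$$

Translation by $Mv$ maps $\{x\cdot y=N\}$ onto $\{x\cdot y=N'\}$, and $|f_1(x+Mv)-f_1(x)|\ll|v|/W\ll1/K$. Summing with (2.1) and (2.2) gives $R_1(N)-R_1(N')\ll X^6/K$.

Now take $K$ large, $m=(K!)^2$ and $\eta=K^{-5}$. ∎

## 3. Period coordinates and non-escape of mass

Let $q\in\mathcal Q$ live on the closed surface $S$, and let $\Sigma$ be its set of zeros and marked points. Let $(\hat S,\hat\Sigma)$ be the orientation double cover. Put

$$\Lambda=H^1(\hat S,\hat\Sigma;\mathbb Z)^-,\qquad[\sqrt q]=x+iy,\qquad\omega(x,y)=\tfrac12\int_{\hat S}x\wedge y,$$

where the minus sign denotes the anti-invariant part.

The pair $(x,y)\in\Lambda_{\mathbb R}^2$ gives local coordinates on $\mathcal Q$. The area is $\omega(x,y)$, and $\omega$ has rank $\dim H^1(\hat S;\mathbb R)^-=\rho$. The square-tiled surfaces are the points of $\Lambda^2$. They have integer area, and the lattice points of any open cone generate $\Lambda$, so $\omega$ is integral.

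We treat $\mathcal Q$ as an orbifold, so that counting with weights $1/|\mathrm{Aut}|$ becomes ordinary counting in charts. Let $\mathrm{vol}$ be Lebesgue measure normalized by $\Lambda^2$. It is $\mathrm{SL}_2(\mathbb R)$-invariant, and $v_{\mathcal Q}=\mathrm{vol}\{\text{area}\le1\}$ is finite by the theorem of Masur and Veech. Let $\mathrm{sys}$ denote the length of the shortest saddle connection. The sets $\{a\le\text{area}\le b,\ \mathrm{sys}\ge\delta\}$ with $a,\delta>0$ are compact.

A *box* is a small chart $U\times V$, with $U$ and $V$ convex, on which the surfaces $q(x,y)$ share a uniformly nondegenerate triangulation by saddle connections. The piecewise affine map $q(x,y)\to q(x',y)$ preserves the horizontal measured foliation. The same holds with the directions exchanged. Thus:

> **(P)** In a box, the horizontal foliation depends only on $y$, and the vertical foliation depends only on $x$.

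A *diagram* $D$ is the pattern in which the horizontal cylinders of a square-tiled surface are glued along saddle connections, together with the marked points and the integer heights. A diagram determines the horizontal type, and each type arises from finitely many diagrams. The vertical diagram of a surface is the horizontal diagram of its rotation $(-y,x)$.

The flat surfaces with diagram $D$ form a connected family along which $y$ is constant. The class $x$ is given by the saddle connection lengths $\ell_e$ and the twists $t_i$. The only relations say that the top and bottom of the $i$-th cylinder have the same length $w_i$.

Up to the factor $1/|\mathrm{Aut}\,D|$, square-tiled surfaces with diagram $D$ are therefore counted by the points of $\Lambda$ in the cone

$$\mathcal C_D=\{\ell_e>0,\ 0\le t_i<w_i\}.$$

On this cone $|x|\ll\omega(x,y)$. So, for some $\alpha_D>0$, the weighted counts satisfy

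$$\#\{\text{area}\le L\}\sim\alpha_DL^h,\qquad\#\{\text{area}=N\}\ll N^{h-1}. \tag{3.1}$$

**Lemma 3.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for all large $N$, at most $\varepsilon N^{h-1}$ surfaces with diagram $D$ and $N$ squares have $\mathrm{sys}<\delta\sqrt N$.*

*Proof.* We use a thickening argument in the style of Margulis. For a surface $q=q(x,y)$ with diagram $D$ and $N$ squares, put $z=x/N$. This point lies in the bounded polytope $\mathcal C_D\cap\{\omega(\cdot,y)=1\}$.

On this polytope each $\ell_e$ is either non-constant or a positive constant. So for small $\theta$, only $O((\theta N+1)N^{h-2})$ of the points $z$ have some $\ell_e(z)<\theta$. Fix $\theta$ so that this is at most $\varepsilon N^{h-1}/2$ for large $N$.

The remaining points $(z,y)$ lie in a fixed compact family. It suffices to treat those lying in a compact subset of one box $U\times V$. For a small constant $c$, the sets

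$$E_z=\{t(z+u):1\le t\le1+c,\ \omega(u,y)=0,\ |u|<c/N\}\times V$$

lie in the box, are pairwise disjoint, and have volume $\gg N^{1-h}$.

For $y'\in V$, the piecewise affine map $q(z,y)\to q(z+u,y')$ has bounded derivative, with upper right entry $O(1/N)$. It therefore stays uniformly Lipschitz after conjugation by $\Delta=\mathrm{diag}(\sqrt N,1/\sqrt N)$. Note that $\Delta\,q(z,y)=q/\sqrt N$. So if $\mathrm{sys}(q)<\delta\sqrt N$, then

$$\Delta E_z\subset\{\text{area}\le C,\ \mathrm{sys}\le C\delta\},$$

with $C$ independent of $N$ and $\delta$. The number of such $z$ is thus

$$\ll N^{h-1}\,\mathrm{vol}\{\text{area}\le C,\ \mathrm{sys}\le C\delta\}.$$

This volume tends to $0$ with $\delta$, because $v_{\mathcal Q}$ is finite. ∎

## 4. Proof of Theorem B

Let $\Gamma\subset\mathrm{Aut}(\Lambda,\omega)$ be the monodromy group of $\mathcal Q$. A diagram $D$ determines a $\Gamma$-orbit of classes $y\in\Lambda$. Let $\nu_D$ be the probability measure on $\Lambda\otimes\widehat{\mathbb Z}$ whose reduction modulo each $m$ is uniform on the reduction of this orbit.

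Fix diagrams $D,D'$ in $\mathcal Q$. Let $P_m(a)$ be the probability that $\omega(x,y)\equiv a\pmod m$, for independent $y\sim\nu_D$ and $x\sim\nu_{D'}$. Let $E_\Psi(N)$ be the sum in Theorem B taken over surfaces with horizontal diagram $D$ and vertical diagram $D'$. Put $C_{D,D'}=\alpha_D\alpha_{D'}/v_{\mathcal Q}$. Extend $\Psi$ to $\mathcal Q$ by scale invariance.

**Proposition 4.1.** *For fixed $m$ and $a$,*

$$\sum_{N\le L,\ N\equiv a\ (m)}E_\Psi(N)=\Big(C_{D,D'}P_m(a)\int\Psi\,d\mu+o(1)\Big)L^h.$$

*Proof.* Let $O\subset\Lambda/m\Lambda$ be the orbit determined by $D$. The pairs $(q,b)$ with $b\in O$ form a connected finite cover $\widetilde{\mathcal Q}$, on which $\mathrm{SL}_2(\mathbb R)$ acts. Consider the measures

$$\lambda_T=T^{-2h}\sum_q\frac1{|\mathrm{Aut}\,q|}\,\delta_{(q/T,\ y(q)\bmod m)},$$

summed over square-tiled surfaces with horizontal diagram $D$.

By (P), over a box $\lambda_T$ is a product. Its first factor is the normalized counting measure of $\Lambda/T$, and its second factor is dominated by that measure. Hence every subsequential limit has the form $\phi\cdot\mathrm{vol}$, where $0\le\phi\le1$ and $\phi$ is locally independent of $x$.

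In particular $\phi$ is invariant under $(x,y)\mapsto(x+ty,y)$. By the Mautner phenomenon, a vector in a unitary representation of $\mathrm{SL}_2(\mathbb R)$ fixed by this subgroup is fixed by the whole group. Applying this to $\phi\cdot\mathbf 1_{\text{area}\le r}$ for every $r$, we see that $\phi$ is invariant under $(x,y)\mapsto(-y,x)$. So $\phi$ is also locally independent of $y$, and is therefore constant.

By (3.1) and Lemma 3.1, the restrictions of $\lambda_T$ to $\{\text{area}\le1\}$ are tight and their masses tend to $\alpha_D$. Hence $\phi=\alpha_D/(v_{\mathcal Q}|O|)$, and the whole family $\lambda_T$ converges.

In a box this says the following. The measure $T^{-h}\sum\delta_{y/T}$, summed over $y\equiv b$ giving the diagram $D$, converges to $(\alpha_D/v_{\mathcal Q})\,\nu_D(b)\,dy$. By rotation, the same holds for $x$ and $D'$.

Using (P), multiply these two statements and sum over the pairs of residues with $\omega\equiv a$. The normalized counting measure of surfaces with diagrams $D,D'$ and area $\equiv a$ then converges to $C_{D,D'}P_m(a)\,\mathrm{vol}/v_{\mathcal Q}$. Take $T=\sqrt L$ and integrate $\Psi\cdot\mathbf 1_{\text{area}\le1}$, using tightness again. ∎

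**Theorem 4.2.** *If $\rho\ge4$, the law of $\omega(x,y)$ on $\widehat{\mathbb Z}$ has a continuous density $\mathfrak S$ with respect to Haar measure, and*

$$E_\Psi(N)=\Big(h\,C_{D,D'}\,\mathfrak S(N)\int\Psi\,d\mu+o(1)\Big)N^{h-1}.$$

*Proof.* Assume $|\Psi|\le1$. Fix $\varepsilon>0$ and take $\delta$ from Lemma 3.1. Choose a compactly supported continuous function $0\le\psi\le1$ on $\mathcal Q$ equal to $1$ on $\{1\le\text{area}\le2,\ \mathrm{sys}\ge\delta\}$. For $N\le N'\le2N$,

$$E_\Psi(N')=\sum_{q}\frac{(\psi\Psi)(q/\sqrt N)}{|\mathrm{Aut}\,q|}+O(\varepsilon N^{h-1}),$$

where $q$ runs over surfaces with diagrams $D,D'$ and $N'$ squares.

Split $\psi\Psi$ among finitely many boxes by a partition of unity. In each box approximate it uniformly by a finite sum of products $\phi_1(x)\phi_2(y)$. By the upper bound in Proposition 2.1, a fine enough approximation changes the sum by $O(\varepsilon N^{h-1})$.

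By (P), the two diagram conditions can be absorbed into the two factors. What remains is a fixed finite linear combination of sums $R(N')$ as in Proposition 2.1, with $X\asymp\sqrt N$ and with $f,F$ independent of $N'$. Hence there are $m_0$ and $\eta_0$ such that, for large $N$,

$$E_\Psi(N')=E_\Psi(N)+O(\varepsilon N^{h-1})\quad\text{if }N\le N'\le(1+\eta_0)N\text{ and }N'\equiv N\ (m_0).$$

Let $m$ be a multiple of $m_0$, and let $\eta\le\eta_0$. Average over the $\eta N/m+O(1)$ integers $N'\equiv N\pmod m$ in $(N,(1+\eta)N]$, and apply Proposition 4.1. Letting $N\to\infty$ and then $\eta\to0$ gives

$$\limsup_{N\to\infty}\Big|\frac{E_\Psi(N)}{N^{h-1}}-h\,C_{D,D'}\,mP_m(N)\int\Psi\,d\mu\Big|\ll\varepsilon. \tag{4.1}$$

The functions $mP_m$ are periodic. So (4.1) with $\Psi=1$ shows that they are uniformly Cauchy along $m=k!$. Their limit $\mathfrak S$ is continuous on $\widehat{\mathbb Z}$ and is the density of the law of $\omega(x,y)$. Now (4.1) gives the asymptotic formula. ∎

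Theorem B follows by summing over the finitely many pairs of diagrams of types $\gamma_1,\gamma_2$.

## 5. Proof of Theorem A

Let $\mathcal Q$ now be the principal stratum. Then $\Sigma=Z\cup\Pi$, where $Z$ consists of $4g-4+n$ simple zeros and $\Pi$ of $n$ simple poles. The preimage of $\mathcal Q$ in the bundle of quadratic differentials over Teichmüller space is the complement of a proper analytic subset, so it is connected. Here $h=\rho=d$.

All other strata have smaller dimension, and contribute $O(N^{d-2})$ by (3.1). Together with (1.1), this shows that every multicurve type occurs horizontally in $\mathcal Q$. Proposition 4.1 with $m=1$ gives $\sum C_{D,D'}=C(\gamma_1,\gamma_2)$. It remains to show that, for each pair $D,D'$ of types $\gamma_1,\gamma_2$, the density $\mathfrak S$ is the product in Theorem A.

The periods of the class $y$ of a diagram are generated by the cylinder heights. So $\nu_D$ and $\nu_{D'}$ are carried by vectors that are primitive in every $\Lambda_p=\Lambda\otimes\mathbb Z_p$.

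A cylinder, in any direction, has a class $c\in\Lambda$ dual to the two lifts of its core, both oriented in the direction of the cylinder. Shearing the cylinder through a full twist is a loop in $\mathcal Q$. Its monodromy is $T_c^{\pm1}$, where

$$T_c^k(z)=z+k\,\omega(z,c)\,c.$$

We call any parallel transport of such a $c$ a *cylinder class*. By continuity, the measures $\nu_D$ are invariant under $T_c^k$ for all $k\in\widehat{\mathbb Z}$. For $k\in\mathbb Z_p$ this map acts only on the factor $\Lambda_p$.

### 5.1 Odd primes

**Lemma 5.1.** *For odd $p$, the maps $T_c^k$ with $k\in\mathbb Z_p$ generate a group acting transitively on the primitive vectors of $\Lambda_p$.*

*Proof.* Take a surface in $\mathcal Q$ with one horizontal cylinder, of height one and class $c_0$. Each horizontal saddle connection appears once on each boundary circle, or twice on the top, or twice on the bottom. An element of $\Lambda$ is given by an integer twist and integer lengths $\ell_e$, where the lengths of the second and third kinds have equal sums. The class $c_0$ is the unit twist, and $\omega(z,c_0)$ is the circumference.

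If $e$ is of the first kind, the segment joining the midpoints of its two copies is a closed regular geodesic. Up to sign, its cylinder class has $\ell_e=1$ and all other lengths $0$.

Let $e$ be of the second kind and $e'$ of the third. Make their lengths close to $1$ and all other lengths very small. Twist so that the two copies of $e$ lie almost directly above those of $e'$. There is then a nearly vertical closed regular geodesic crossing $e$ and $e'$ once each, and no other horizontal saddle connection. Up to sign, its class has $\ell_e=\ell_{e'}=1$ and all other lengths $0$.

These length vectors generate all integer solutions of the relation. Hence $\Lambda$ is generated by cylinder classes $c_0,c_1,\dots,c_r$ with $\omega(c_j,c_0)\in\{1,2\}$ for $j\ge1$. Over $\mathbb Z_p$ we rescale them so that $\omega(c_j,c_0)=1$.

The deck involution fixes $\hat\Sigma$ pointwise, so $\Lambda_p=H^1(\hat S;\mathbb Z_p)^-$. By Poincaré duality, $\omega$ is unimodular on $\Lambda_p$.

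Let $z=sc_0+\sum_{j\ge1}t_jc_j$ be primitive, and put $\tau=\sum t_j=\omega(z,c_0)$. Whenever $\omega(z,c_j)$ is a unit, we may add any multiple of $c_j$ to $z$. By unimodularity some $\omega(z,c_j)$ is a unit, so we can make $\tau$ a unit.

While $\tau$ is a unit we may change $s$ freely. We can thus make any chosen $\omega(z,c_j)$ a unit, and then change $t_j$ freely. For each $j\ge2$ in turn, change $t_1$ so that $\tau$ and $\tau-t_j$ are both units, which is possible since $p\ge3$. Then set $t_j=0$. Finally set $t_1=1$ and $s=0$. This takes $z$ to $c_1$. ∎

It follows that $\nu_D$ is the product of a measure on $\Lambda_2$ and the uniform measures on the primitive vectors of $\Lambda_p$, for $p$ odd. The same holds for $\nu_{D'}$. So the law of $\omega(x,y)$ is a product over primes.

For $p$ odd and $y$ primitive, $\omega(\cdot,y)$ pushes Haar measure on $\Lambda_p$ to Haar measure on $\mathbb Z_p$. It pushes the restriction to $p\Lambda_p$ to the measure with density $p^{1-d}\mathbf 1_{p\mathbb Z_p}$. The local density at $p$ is therefore

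$$\frac{1-\mathbf 1_{p\mid N}\,p^{1-d}}{1-p^{-d}}.$$

The product of these densities converges uniformly. It remains to find the density $\sigma_2$ on $\mathbb Z_2$.

### 5.2 Reduction modulo two

For $z\in\Lambda_2$ define $\bar z\in H^1(S,\Sigma;\mathbb F_2)$ by $\bar z(e)=z(\tilde e)\bmod2$, where $\tilde e$ is either lift of the arc $e$. Then $\bar z=0$ exactly when $z\in2\Lambda_2$. On a square-tiled surface, $\bar y$ and $\bar x$ are the mod $2$ intersection pairings with the horizontal and vertical multicurves.

Let $[z]$ be the image of $\bar z$ in $H^1(S;\mathbb F_2)$. If $[z]=0$, then $\bar z$ is the coboundary $\langle A\rangle$ of a subset $A\subset\Sigma$, unique up to complement.

**Lemma 5.2.** *We have $\omega(x,y)\equiv[x]\cdot[y]\pmod2$. If $\bar x=\langle A\rangle$ and $\bar y=\langle B\rangle$, then $\omega(x,y)\equiv2|A\cap B|\pmod4$. In particular $|A|$ is even.*

*Proof.* A large dilate of a box contains every pair of residues modulo $4$. So we may assume that $(x,y)$ is a square-tiled surface. Its squares correspond to the crossings of the two multicurves, which proves the first claim.

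For the second, $\mathbf 1_A$ extends to an $\mathbb F_2$-valued function on the vertices of the tiling that changes exactly along horizontal edges. Likewise $\mathbf 1_B$ extends to a function that changes exactly along vertical edges. Each square has exactly one corner where both functions equal $1$. A regular vertex carries $4$ corners, and a point of $\Sigma$ carries $2$ or $6$. This proves the congruence. Taking $y=x$ in it shows that $|A|$ is even. ∎

Let $G$ be the group of mapping classes of $(S,\Sigma)$ induced by loops in $\mathcal Q$. Give the zeros their own colour. Call a simple arc between two points of $\Sigma$ *admissible* if the full twist about it lies in $G$.

**Lemma 5.3.** *Suppose $(g,n)\ne(2,0),(1,2)$.*

1. *$G$ induces every colour-preserving permutation of $\Sigma$.*
2. *Any two points of $\Sigma$ are joined by an admissible arc.*
3. *Let $y\in\Lambda_2$ satisfy $[y]\ne0$, and let $E\subset\Sigma$ have even size. Then some pure braid in $G$ adds $\langle E\rangle$ to every class of $H^1(S,\Sigma;\mathbb F_2)$ lying over $[y]$.*

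*Proof.* In genus $0$ every configuration of zeros and poles occurs. This gives (1) and (2), and (3) is vacuous.

Let $g\ge1$, so that $2g+n\ge5$. Fix the complex structure on $S$. The bundle $\mathcal L=K_S^2(\Pi)$ has degree at least $2g+1$ and is therefore very ample. Let $\Omega\subset H^0(\mathcal L)$ be the set of sections with simple zeros, none of them in $\Pi$. We use the fact that a nonempty Zariski-open subset of a smooth connected complex variety is connected, and that its fundamental group surjects onto that of the variety.

*(1)* We follow the proof of the uniform position theorem [ACGH, Ch. III]. A general tangent hyperplane to the embedded curve is simply tangent at one point, is transverse elsewhere, and misses $\Pi$. A small loop in $\Omega$ around the corresponding section gives a half twist $\tau$ exchanging two zeros $z_1,z_2$.

By very ampleness, the triples $(s,z_1,z_2)$ with $z_1\ne z_2$ and $s(z_1)=s(z_2)=0$ form a vector bundle over the space of ordered pairs of distinct points. Those with $s\in\Omega$ form a Zariski-open subset. So loops in $\Omega$ act doubly transitively on $Z$. Together with $\tau$, they induce all permutations of $Z$. We also see that there is a loop $b$ in $\Omega$ along which $z_1$ traces any prescribed homology class while $z_2$ traces the zero class.

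Similarly, the pairs $(\Pi,s)$ with $s\in\Omega$ form a Zariski-open subset of a vector bundle over the configuration space of the poles. So every colour-preserving braid of the poles lifts to a loop in $\mathcal Q$. This proves (1).

*(2)* By (1), it suffices to treat one pair of points for each pair of colours. For two zeros use $\tau^2$.

For a zero and a pole $a$, take a general section vanishing at $a$. By Bertini's theorem its zeros are simple and avoid $\Pi\setminus\{a\}$. A small loop around this section moves one zero once around $a$.

For two poles, shear a cylinder whose core bounds a disc containing exactly these two punctures. By Gauss–Bonnet the disc contains no zeros.

*(3)* Consider a pure braid in $G$ in which each $a\in\Sigma$ traces the class $\kappa_a\in H_1(S;\mathbb F_2)$. It adds $\langle E\rangle$ to each class over $[y]$, where $E=\{a:[y](\kappa_a)=1\}$. The sets arising in this way form a group under symmetric difference. They have even size by Lemma 5.2.

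In the commutator of $b$ and $\tau$, both $z_1$ and $z_2$ trace the prescribed class modulo $2$, and all other points trace zero. So $\{z_1,z_2\}$ arises, and by conjugation so does every pair of zeros.

Next, move one pole $a$ around a loop on which $[y]$ is $1$, keeping the other poles fixed. Undo the resulting permutation of the zeros by a loop in $\Omega$. This gives a set $E$ with $E\cap\Pi=\{a\}$. These sets and the pairs of zeros generate all even subsets of $\Sigma$. ∎

### 5.3 The density at two

Let $y$ and $x$ be independent, distributed as the $2$-adic parts of $\nu_D$ and $\nu_{D'}$.

**Case (a).** The principal stratum over Teichmüller space is connected, so $G$ acts on $H^1(S;\mathbb F_2)$ through the full symplectic group. Hence $[x]$ and $[y]$ are uniform among nonzero classes. By Lemma 5.2, $\omega(x,y)$ is odd with probability $2^{2g-1}/(2^{2g}-1)$.

Nonseparating cylinders exist, so every nonzero class equals $[c]$ for some cylinder class $c$. Condition on $[x]$ and $[y]$, and choose $c$ with $[x]\cdot[c]=[y]\cdot[c]=1$. The map $T_c^{2k}$ preserves the conditional law of $x$, and

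$$\omega(T_c^{2k}x,y)=\omega(x,y)+2k\,\omega(x,c)\,\omega(c,y).$$

Taking $k$ Haar-random in $\mathbb Z_2$ shows that $\omega(x,y)$ is uniform within each parity class. This proves (a).

**Cases (b) and (c).** The full twist about an admissible arc $e$ lifts to the square of the Dehn twist about the closed curve over $e$. The choice of lift does not matter, because rotation by $\pi$ shows that $-1\in\Gamma$. We obtain $\Theta_e\in\Gamma$, acting trivially on $\Lambda/2\Lambda$, with

$$\omega(\Theta_e^kx,y)=\omega(x,y)\pm4k\,x(\tilde e)\,y(\tilde e).$$

Condition on $\bar x$ and $\bar y$. As in case (a), $\omega(x,y)$ is uniform within each class modulo $4$, provided that

$$\bar x(e)=\bar y(e)=1\quad\text{for some admissible arc }e. \tag{5.1}$$

In case (b), say $\bar x=\langle A\rangle$ and $[y]\ne0$. By primitivity there are $a\in A$ and $a'\notin A$. Join them by an admissible arc $e$, so that $\bar x(e)=1$. If $\bar y(e)=0$, replace $e$ by its image under a braid from Lemma 5.3(3), with $E$ containing exactly one of $a,a'$. This establishes (5.1).

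By Lemma 5.2, $\omega(x,y)$ is even. By Lemma 5.3(3), the law of $\bar y$ is invariant under adding $\langle\{a,a'\}\rangle$. This changes $\omega(x,y)$ by $2$ modulo $4$, again by Lemma 5.2. So $\omega(x,y)$ is uniform on $2\mathbb Z_2$, which proves (b).

In case (c), $\bar x=\langle A\rangle$ and $\bar y=\langle B\rangle$, where $A$ and $B$ are nonempty proper subsets of $\Sigma$. Any two nontrivial bipartitions of a set separate some common pair of points. So (5.1) follows from Lemma 5.3(2).

On a surface with diagram $D$ we have $B=\Sigma\cap Y$, where $Y$ is bounded by the cores of the cylinders of odd height. If $Y$ contains $l$ poles, then it contains $l-2\chi(Y)$ zeros by Gauss–Bonnet. By Lemma 5.3(1), $B$ and $A$ are therefore, up to complement, independent uniformly permuted copies of $A(\gamma_1)$ and $A(\gamma_2)$. By Lemma 5.2, $\omega(x,y)$ is $0$ or $2$ modulo $4$ with probabilities $(1+\beta)/2$ and $(1-\beta)/2$. This proves (c).

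### 5.4 The two hyperelliptic cases

The hyperelliptic quotient $\pi$ maps $S_{2,0}$ to $S_{0,6}$, and $S_{1,2}$ to $S_{0,5}$. We give the branch points one colour and, in the second case, the image of the two punctures another.

By Birman–Hilden theory [BH, L], $\pi$ identifies the isotopy classes of essential simple closed curves. It also identifies the mapping class groups modulo the hyperelliptic involution. The full preimage of a curve is either one separating curve or two parallel copies of a nonseparating curve. Taking full preimages doubles intersection numbers.

So $\gamma_i=t_i\,\pi^{-1}(\gamma_i')$ with $\gamma_i'$ primitive. Here $t_i=\frac12$ if some nonseparating component of $\gamma_i$ has odd weight, and $t_i=1$ otherwise. Put $t=2t_1t_2$.

Square-tiled surfaces correspond to mapping class group orbits of filling pairs of multicurves, with area equal to intersection number [A1]. Hence $s^=(\gamma_1,\gamma_2,N)$ is a constant multiple of $s^=(\gamma_1',\gamma_2',N/t)$. The genus-zero case of Theorem A now gives the theorem for these two surfaces, with

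$$\sigma_2(N)=t\,\sigma_2'(N/t), \tag{5.2}$$

where $\sigma_2'$ is given by (c) for $\gamma_1',\gamma_2'$. This completes the proof of Theorem A. ∎

For example, two separating simple closed curves in genus two have $\sigma_2(N)=4\cdot\mathbf 1_{4\mid N}$. For two nonseparating curves, (5.2) gives $\sigma_2(N)=1-(-1)^N/15$, in agreement with (a).

## 6. Proof of Corollary C

We use the correspondence of [DGZZ1] between meanders and square-tiled spheres with one horizontal and one vertical band of squares.

Meanders with $k$ minimal arcs and no maximal arc come from spheres with $k$ poles. Each sphere gives $O(N)$ meanders, so by (3.1) there are $O(N^{2k-6})$ of them. This is negligible.

Meanders with a maximal arc come from spheres with $n=k+1$ poles, and each sphere gives $2n/|\mathrm{Aut}|$ meanders. By [DGZZ1, Theorem 1.1], the number with at most $2N$ crossings is asymptotic to

$$\frac{(2/\pi^2)^{k-2}}{k!\,(k-3)!}\binom{2k-2}{k-1}^2\frac{N^{2k-4}}{2k-4}.$$

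Label the poles, and apply Theorem A(c), with $d=2k-4$ and $2N$ squares, to all pairs of types of simple closed curves. It remains to show that the mean of $\beta$, with weights $c(\gamma_1)c(\gamma_2)$, is $-b_k$.

A curve enclosing a given set of $j$ poles has frequency proportional to $\binom{n-4}{j-2}$; see [M] and [A1, §5]. This is also the number of ways to choose the $j-2$ zeros it encloses. So the mean of $\beta$ is $\mathbb E(-1)^{|A\cap B|}$, where $A\triangle Z$ and $B'=B\triangle Z$ are independent uniform subsets of size $k-1$ of the $(2k-2)$-element set $\Sigma$.

The set $A$ contains $j$ poles with probability $\binom{k+1}j\binom{k-3}{j-2}\big/\binom{2k-2}{k-1}$. In that case $|A|=2j-2$ and $|A\cap Z|=j-2$.

By symmetry, the mean of $(-1)^{|A\cap B'|}$ over $B'$ equals its mean over all sets $A$ of size $2j-2$ with $B'$ fixed. This is the coefficient of $t^{2j-2}$ in $(1-t^2)^{k-1}$, divided by $\binom{2k-2}{2j-2}$. Multiplying by $(-1)^{|A\cap Z|}$ gives

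$$\mathbb E_B(-1)^{|A\cap B|}=-\binom{k-1}{j-1}\Big/\binom{2k-2}{2j-2}.$$

Averaging over $j$ gives $-b_k$. ∎

## References

- [A1] F. Arana-Herrera, *Counting square-tiled surfaces with prescribed real and imaginary foliations and connections to Mirzakhani's asymptotics for simple closed hyperbolic geodesics*, arXiv:1902.05626.
- [A2] F. Arana-Herrera, *Effective count of square-tiled surfaces with prescribed real and imaginary foliations in connected components of strata*, arXiv:2207.04091.
- [ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.
- [BH] J. Birman, H. Hilden, *On isotopies of homeomorphisms of Riemann surfaces*, Ann. of Math. 97 (1973).
- [DGZZ1] V. Delecroix, É. Goujard, P. Zograf, A. Zorich, *Enumeration of meanders and Masur–Veech volumes*, Forum Math. Pi 8 (2020); arXiv:1705.05190.
- [DGZZ2] V. Delecroix, É. Goujard, P. Zograf, A. Zorich, *Masur–Veech volumes, frequencies of simple closed geodesics, and intersection numbers of moduli spaces of curves*, Duke Math. J. 170 (2021).
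- [DGZZ3] V. Delecroix, É. Goujard, P. Zograf, A. Zorich, *Higher genus meanders and Masur–Veech volumes*, Ann. Inst. Fourier (online 2026); arXiv:2304.02567.
- [EMM] A. Eskin, M. Mirzakhani, A. Mohammadi, *Effective counting of simple closed geodesics on hyperbolic surfaces*, arXiv:1905.04435.
- [He] V. He, *Uniform lower bounds for simple closed curves on nonpositively curved surfaces*, arXiv:2612.00276.
- [HI] D. Hart, A. Iosevich, *Sums and products in finite fields: an integral geometric viewpoint*, Contemp. Math. 464 (2008).
- [L] F. Luo, *Automorphisms of the complex of curves*, Topology 39 (2000).
- [M] M. Mirzakhani, *Growth of the number of simple closed geodesics on hyperbolic surfaces*, Ann. of Math. 168 (2008).
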